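# The dual canonical basis consists of Lefschetz thimbles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frenkel, Kirillov and Varchenko realized the dual canonical basis of a tensor product of $U_q\mathfrak{sl}_2$-modules by cycles in a configuration space. We construct such cycles for every symmetrizable Kac–Moody algebra and all dominant integral highest weights. They are the Lefschetz thimbles of the master function with real marked points, including those coming from its singularities at infinity. In particular, the thimble of every nondegenerate solution of the Bethe equations at a dominant weight is, up to orientation, a dual canonical basis vector. The opposite thimbles give the canonical basis.

## 1. Previous results and what is new

Frenkel, Kirillov and Varchenko [FKV, Theorem 4.3] proved that for $\mathfrak{sl}_2$ the dual canonical basis of $V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}$ is represented in twisted homology by products of non-crossing arcs. They left two problems open. The first is to treat other Lie algebras. The second is to connect their cycles with the critical points of the master function, from which Varchenko [V2] had obtained the crystal base.

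The best related results I know are the following.

* The modules and their contravariant forms have homological models in higher rank, due to Schechtman–Varchenko [SV, V1]. Bigelow–Martel [BM] give an integral version for semisimple Lie algebras, including PBW bases. These results do not identify the cycles that form the canonical basis.
* The natural diagrammatic extension of the $\mathfrak{sl}_2$ answer fails for $\mathfrak{sl}_3$, by Khovanov–Kuperberg [KK].
* The canonical basis of a tensor product exists in all symmetrizable types [L, BW]. In symmetric type it has a categorical description, due to Webster and others; see [BW, Theorem 2.12].
* Thimbles of the master function are used as integration cycles by Gaiotto–Witten [GW], and in a categorified setting by Aganagic [A]. Reality of the critical points for real marked points is known, in type A by Mukhin–Tarasov–Varchenko [MTV].

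The new result is that **the thimbles are exactly the dual canonical basis** (Theorems 1 and 2). The identity holds over $\mathbb Z[q^{\pm1}]$, in every symmetrizable type, and for every real position of the marked points. It involves no limit, no change of basis, and no assumption that the Bethe ansatz is complete. This solves the first problem and gives a direct connection of the kind asked for in the second. To my knowledge the identification with thimbles is new even for $\mathfrak{sl}_2$. The cycles are specified by Picard–Lefschetz theory; I do not give planar pictures for them in higher rank.

The proof adapts the characterization of canonical bases by integrality, bar invariance and almost orthonormality, due to Kashiwara and Lusztig [L, 14.2]. The master function has almost constant argument on a thimble. This bounds from below the $q$-order of the self-intersection of the thimble, and hence the orders of its coefficients in the dual canonical basis. Complex conjugation gives the opposite bound, so the coefficients are integers.

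## 2. Statement of the results

### 2.1. The basis

Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra with simple roots $\alpha_i$, $i\in I$. Normalize the form so that $(\alpha_i,\alpha_i)=2d_i$ with $d_i\in\mathbb Z_{>0}$, and let $(\rho,\alpha_i)=d_i$. Put
$$q_i=q^{d_i},\qquad A=\mathbb Z[q^{\pm1}],\qquad \mathbb K=\mathbb Z((q)).$$
In $U_q\mathfrak g$, the element $K_i$ acts on weight $\mu$ by $q^{(\alpha_i,\mu)}$, and
$$[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\quad \Delta F_i=F_i\otimes1+K_i\otimes F_i,\quad \Delta E_i=E_i\otimes K_i^{-1}+1\otimes E_i .$$
These are the conventions of [L] with $v=q^{-1}$ and the tensor factors reversed. Our $q$ is the inverse of the $q$ of [FKV].

Let $V=V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}$, where $V_{\lambda_p}$ is irreducible with dominant integral highest weight $\lambda_p$ and highest vector $\eta_p$. Fix $0\ne\nu=\sum\nu_i\alpha_i$ with $\nu_i\in\mathbb Z_{\ge0}$. Put $l=\sum\nu_i$, $\lambda=\sum\lambda_p$ and $\mu=\lambda-\nu$. **Except in Theorem 2, $\mu$ is assumed dominant.**

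The functionals on the weight space $V[\mu]$ that vanish on $V[\mu]\cap\sum_iF_iV$ are the singular vectors of weight $\mu$ in the contragredient module. They have a basis $\mathcal B$ consisting of dual canonical basis vectors; see (A2) in §3. The cardinality of $\mathcal B$ is the multiplicity of $V_\mu$ in $V$.

### 2.2. The homology

Fix real numbers $z_1<\dots<z_n$. Assign to each $a\in\{1,\dots,l\}$ a simple root $\alpha(a)$, its *colour*, so that $\sum_a\alpha(a)=\nu$. The reciprocal of the usual master function is the rational function
$$f(x)=\prod_{a,p}(x_a-z_p)^{(\alpha(a),\lambda_p)}\prod_{a<a'}(x_a-x_{a'})^{-(\alpha(a),\alpha(a'))}.$$
Let $Y\subset\mathbb C^l$ be the complement of the hyperplanes that occur with nonzero exponent. The group $\Sigma$ of colour-preserving permutations acts freely on $Y$ and preserves $f$. Put $X=Y/\Sigma$, and let $\varepsilon$ be the integral sign local system on $X$. Put
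$$\widetilde X=\{(x,\zeta)\in X\times\mathbb C: e^\zeta=f(x)\},\qquad \tau(x,\zeta)=(x,\zeta+2\pi\mathrm i).$$

Let $L$ be the rank one local system of $A$-modules on $X$ whose chains are $\varepsilon$-chains equipped with a branch of $\zeta$, subject to $\tau=q^2$. Let $H$ be the $l$-th homology of the complex of locally finite $L$-chains with bounded support. Write $H_{\mathbb K}$ for the same group with coefficients in $L_{\mathbb K}=L\otimes_A\mathbb K$.

A *chamber* is a component of $Y\cap\mathbb R^l$, taken modulo $\Sigma$. We regard it as an $L$-cycle by giving it the standard orientation, a branch with $\operatorname{Im}\zeta=k\pi$, and the coefficient $q^{-k}$. This does not depend on the branch. As in [FKV], the bounded chambers form a basis of $H$ (Lemma 2).

A *word* is a sequence containing each letter $i$ exactly $\nu_i$ times, together with markers $z_1,\dots,z_n$ in this order. Define $v_w\in V[\mu]$ by reading $w$ from right to left, starting with $1$ in the trivial module. A letter $i$ applies $F_i$, and a marker $z_p$ applies $\eta_p\otimes(\cdot)$.

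A generic point of a chamber $\Delta$ determines a word $w$, by reading the real line from left to right. The vector $v_\Delta=v_w$ depends only on $\Delta$. Indeed, $F_i$ commutes with $F_j$ when $(\alpha_i,\alpha_j)=0$, and with $\eta_p\otimes(\cdot)$ when $(\alpha_i,\lambda_p)=0$. For $\varphi$ in the span of $\mathcal B$, put
$$\operatorname{cyc}(\varphi)=\sum_\Delta\varphi(v_\Delta)\,\Delta .$$
Only bounded chambers occur, since an unbounded chamber has a word that begins or ends with a letter. This is the standard identification of singular vectors with cycles.

Suppose that $C,C'$ are $l$-cycles and that the support of $C$ meets the complex conjugate of the support of $C'$ in a compact set. Let $\{C,C'\}$ be the intersection number of $C$ with the conjugate of $C'$. A pair of points $(x,\zeta)\in C$, $(\bar x,\zeta')\in C'$ is counted with weight
$$q^{(\operatorname{Im}\zeta+\operatorname{Im}\zeta')/\pi}.$$
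The exponent is an even integer, and the pairing is bilinear. We fix the overall sign of all intersection numbers so that $(1-\mathrm i)\mathbb R^l$ meets $\mathbb R^l$ positively.

### 2.3. Thimbles

Lemma 6 provides a finite conjugation-invariant set $\Omega\subset\mathbb C^*$, containing the critical values, outside which $f:X\to\mathbb C^*$ is a locally trivial fibration. It also provides a parallel transport under which compact sets stay bounded as $f\to0$ along a ray. Since $f$ need not be proper, $\Omega$ may contain values that are not critical.

Put $\widetilde\Omega=\exp^{-1}\Omega$. Choose $\delta>0$ so that $5\delta$ is smaller than every nonzero distance between points of $\widetilde\Omega$, and than every nonzero distance between their imaginary parts. For $Q\subset\mathbb C$, let $\widetilde X(Q)$ be the part of $\widetilde X$ where $\zeta\in Q$.

For $t=e^\omega\in\Omega$, let $B_\omega$ be the closed disc of radius $\delta$ about $\omega$. The *vanishing group* at $t$ is
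$$\Lambda_t=H_l\big(\widetilde X(B_\omega),\,\widetilde X(\omega+\mathrm i\delta);\ \varepsilon\big).$$
Different choices of $\omega$ are identified by $\tau$. The conjugate of a class in $\Lambda_{\bar t}$ is a relative cycle over $B_\omega$ with boundary over $\omega-\mathrm i\delta$. Intersecting with it gives a pairing
$$\langle\ ,\ \rangle:\Lambda_t\times\Lambda_{\bar t}\to\mathbb Z .$$
These groups and pairings involve neither $q$ nor the quantum group.

Represent $\gamma\in\Lambda_t$ by a finite chain, the *head*. Attach a *tail* by transporting its boundary from $\omega+\mathrm i\delta$ up to $\omega+2\mathrm i\delta$, and then horizontally to $\operatorname{Re}\zeta=-\infty$. The result is the *thimble* $T_\omega(\gamma)\in H$. Going to $+\infty$ instead gives the *opposite thimble* $T^\vee_\omega(\gamma)$, a locally finite cycle. For real $t$ put
$$T(\gamma)=q^{-\operatorname{Im}\omega/\pi}\,T_\omega(\gamma),\qquad T^\vee(\gamma)=q^{-\operatorname{Im}\omega/\pi}\,T^\vee_\omega(\gamma).$$
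These do not depend on the choice of $\omega$.

A nondegenerate critical point $c\in X$ defines a class $\gamma_c\in\Lambda_{f(c)}$, up to sign: its vanishing disc over $[\omega,\omega+\mathrm i\delta]$. The corresponding thimble is the classical Lefschetz thimble, an embedded open $l$-cell.

### 2.4. The theorems

**Theorem 1.** *Let $\mu$ be dominant, and let $z_1<\dots<z_n$ be any real numbers.*

1. *If $t\in\Omega$ is not real, all thimbles at $t$ are zero in $H$.*
2. *If $t\in\Omega$ is real, the form on $\Lambda_t$ is symmetric and positive semidefinite. Its radical is the kernel of $T$, and $\Lambda_t/\mathrm{rad}$ has an orthonormal $\mathbb Z$-basis, necessarily unique up to signs.*
3. *With suitable signs, the union of these bases over all real $t\in\Omega$ can be indexed bijectively as $\{\gamma_b\}_{b\in\mathcal B}$, so that*
$$T(\gamma_b)=\operatorname{cyc}(b).$$
4. *We have $\{T^\vee(\gamma_b),T(\gamma_{b'})\}=\delta_{bb'}$. Thus the opposite thimbles, as functionals on the span of $\mathcal B$, form the canonical basis of $(V/\sum_iF_iV)[\mu]$.*
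5. *Every nondegenerate critical point $c\in X$ is fixed by conjugation, and $T(\gamma_c)=\pm\operatorname{cyc}(b_c)$ for some $b_c\in\mathcal B$. The map $c\mapsto b_c$ is injective.*

As in [FKV], whole weight spaces are obtained by adding one marked point.

**Theorem 2.** *Let $\mu=\lambda-\nu$ be arbitrary. Add a point $z_0<z_1$ with a dominant integral weight $\lambda_0$ such that $\lambda_0+\mu$ is dominant and $\langle\lambda_0,\alpha_i^\vee\rangle\ge\nu_i$ for all $i$. Then the thimbles of Theorem 1(3) for the enlarged data are exactly the cycles*
$$\sum_{\Delta\subset(z_0,z_n)^l} b(v_\Delta)\,\Delta ,$$
*where $b$ runs over the entire dual canonical basis of $V[\mu]$. Here $v_\Delta\in V[\mu]$ is formed from the word of $\Delta$ with its initial marker $z_0$ deleted.*

For $\mathfrak{sl}_2$ and $z_0=0$, the displayed formula is the isomorphism [FKV, (2.6)] written in the basis of chambers. One sees this by flattening the arcs of that formula onto the real line, as in Lemma 3 below. So the cycles of [FKV] have the same chamber expansions as our thimbles.

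**Corollary.** *If $f$ has $|\mathcal B|$ nondegenerate critical points in $X$, then $c\mapsto b_c$ is a bijection. Every element of $\mathcal B$ is then represented by one embedded cell, the thimble of one critical point.*

The hypothesis holds for generic $z$ for $\mathfrak{sl}_2$ with arbitrary weights [ScV]. It also holds for generic $z$ for $\mathfrak{sl}_N$ when each factor is the vector representation or its dual [MV1], which includes the spaces where webs fail in [KK]. In general there can be too few critical points [MV2]. This is why Theorem 1 uses the full groups $\Lambda_t$.

## 3. Algebraic preliminaries

Define $e_i=(q_i^{-1}-q_i)K_iE_i$ on integrable modules. On $U^-$ define $e_i$ by $e_i1=0$ and
$$e_iF_j=q^{-(\alpha_i,\alpha_j)}F_je_i+\delta_{ij}.\tag{1}$$
We use three published facts.

**(A1)** ([L, 27.3], [BW, Theorem 2.9].) The module $V$ has an antilinear involution $\Psi$ that commutes with the $F_i$ and satisfies $\Psi(\eta_1\otimes y)=\eta_1\otimes\Psi y$. The canonical basis is the unique $\Psi$-fixed basis that differs from the tensor product of the canonical bases by coefficients in $q\mathbb Z[q]$. The transition matrix is unitriangular. In particular, each $v_w$ is $\Psi$-fixed, and $\eta_1\otimes y$ is canonical whenever $y$ is.

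**(A2)** ([L, 27.1.8], [BW, Remark 2.10].) For dominant $\mu$, the space $V[\mu]\cap\sum_iF_iV$ is spanned by a subset of the canonical basis. (It is the weight $\mu$ part of the sum of the isotypic components with highest weight greater than $\mu$.) We let $\mathcal B$ consist of the duals of the remaining canonical vectors of weight $\mu$.

**(A3)** ([L, 14.2.3, 19.3.3].) Each of $U^-$ and $V_{\lambda_p}$ has a symmetric form for which the generator has norm $1$ and $e_i$ is adjoint to $F_i$. The Gram matrix of the canonical basis is the identity modulo $q\mathbb Z[[q]]$. These are Lusztig's forms, multiplied in depth $\sum\beta_i\alpha_i$ by $\prod_i(1-q_i^2)^{\beta_i}$.

Give $V\otimes U^-$ the product form and the mutually adjoint operators
$$F_i=F_i\otimes1+K_i\otimes F_i,\qquad e_i=e_i\otimes1+K_i\otimes e_i .$$
On $V$ we have $e_iF_j-q^{-(\alpha_i,\alpha_j)}F_je_i=\delta_{ij}(1-K_i^2)$. It follows that (1) holds on $V\otimes U^-$.

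Let $M_A$ be the $A$-span of the products of a canonical vector of $V$ and a canonical vector of $U^-$ with total depth $\nu$. Put $M=M_A\otimes_A\mathbb K$. Define $m_w\in M_A$ in the same way as $v_w$, but starting from $1\in U^-$. It again depends only on the chamber of $w$, and the projection $V\otimes U^-\to V$ sends it to $v_w$.

Let $[w]!$ be the product of the quantum factorials $[r]_{q_i}!$ over the maximal runs of $r$ consecutive equal letters $i$ in $w$. It is a unit of $\mathbb K$.

**Lemma 1.** *(a) The vectors $m_w/[w]!$ span $M_A$. The $m_w$ for which $w$ ends with a letter span over $\mathbb K$ the kernel of the projection of $M$ to $V[\mu]$.*

*(b) We have $(m_w,m_{w'})=\sum_\sigma q^{\deg\sigma}$, summed over the colour-preserving bijections $\sigma$ from the letters of $w$ to those of $w'$. Here $\deg\sigma$ receives $-(\alpha_i,\alpha_j)$ for each pair of letters $i,j$ whose order is reversed, and $(\alpha_i,\lambda_p)$ for each letter $i$ that changes sides of $z_p$.*

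*Proof.* (a) The vector $F_i^{(r)}(x\otimes y)$ equals $F_i^{(r)}x\otimes y$ plus integral terms whose first factor has smaller depth. So if $N$ is an $A$-form stable under divided powers, induction on depth shows that $\eta_p\otimes N$ generates $(V_{\lambda_p})_A\otimes N$ under divided powers. Apply this repeatedly, starting from $U^-_A$ or from its augmentation ideal.

(b) Suppose $w$ begins with a letter $i$. Move $F_i$ across the form, and commute $e_i$ through $m_{w'}$ using (1) and
$$e_i(\eta_p\otimes y)=q^{(\alpha_i,\lambda_p)}\eta_p\otimes e_iy .$$
This matches the first letter of $w$ with each letter $i$ of $w'$ in turn, with the stated weight. The case where $w'$ begins with a letter is symmetric. If both words begin with a marker, delete it. Induction on the length finishes the proof. ∎

Let $S=\mathbb K\mathcal B$, regarded as a submodule of $M^*=\operatorname{Hom}_{\mathbb K}(M,\mathbb K)$. By Lemma 1(a) and (A2),
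$$S=\{\varphi\in M^*:\ \varphi(m_w)=0\text{ whenever $w$ begins or ends with a letter}\}.\tag2$$

By (A1) and (A3), the Gram matrix of the defining basis of $M$ is the identity modulo $q\mathbb Z[[q]]$. So the form is perfect, and it induces a form on $M^*$ with the same property for the dual basis. Hence
$$(b,b')\in\delta_{bb'}+q\mathbb Z[[q]]\qquad(b,b'\in\mathcal B).\tag3$$
Write $\operatorname{ord}$ for the $q$-adic order. A nonempty sum of squares of nonzero integers is nonzero, so for $\varphi=\sum\varphi_bb\in S$ we get
$$\operatorname{ord}(\varphi,\varphi)=2\min_b\operatorname{ord}\varphi_b.\tag4$$

## 4. The intersection form

This section proves the integral version that we need of the relation between contravariant forms and intersection forms found in [SV, V1]; see also [BM]. Put $H^c=H_l(X;L_{\mathbb K})$. Let $H^{\rm lf}$ be the $l$-th locally finite homology of $X$ with coefficients in $L_{\mathbb K}$.

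**Lemma 2.** *The groups $H$ and $H_{\mathbb K}$ are free on the bounded chambers. A locally finite $l$-cycle with bounded imaginary parts is homologous to a combination of chambers, through a chain with bounded imaginary parts.*

*Proof.* Multiplying $\operatorname{Im}x$ by a positive number preserves $Y$. So the part of $X$ where $0<|\operatorname{Im}x|\le R$ is a product with $(0,R]$, and its locally finite homology vanishes. By the exact sequence of a closed subset, the part where $|\operatorname{Im}x|\le R$ has the locally finite homology of the union of the chambers.

The same argument applies with the additional condition $|\operatorname{Re}x|\le R$. For large $R$, a bounded chamber contributes one generator in degree $l$. An unbounded chamber is cut to a connected manifold with nonempty boundary, and contributes nothing in degree $l$. Now let $R\to\infty$. ∎

In particular $\operatorname{cyc}:S\to H_{\mathbb K}$ is injective.

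Given a word $w$, choose a real point $(r_a)$ with this word, and put
$$D_w=\{x:\ x_a=s_a-\mathrm i\arctan(s_a-r_a),\ s\in\mathbb R^l\}.$$
Orient it by $s$, and normalize its branch at $s=r$ as for a chamber. The $l$ curves are disjoint and miss the $z_p$, so $D_w$ lies in $Y$ and is closed in $\mathbb C^l$. It meets $\mathbb R^l$ only at $r$, where its tangent space is $(1-\mathrm i)\mathbb R^l$. Therefore, for $C\in H_{\mathbb K}$,
$$\{D_w,C\}=\text{the coefficient in $C$ of the chamber of $w$}.\tag5$$

Define $D'_w$ in the same way, except that all points of a maximal run of equal letters lie on one common curve, with their real parts in increasing order. This set is closed in $Y$. Normalize its branch so that it flattens with coefficient $1$ over the ordering of $r$.

**Lemma 3.** *In $H^{\rm lf}$ we have $D_w=\sum_\Delta(m_w,m_\Delta)\Delta$. Moreover $D_w=q^{k}[w]!\,D'_w$ for some integer $k$.*

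*Proof.* The cycle $D_w$ is a graph over $\mathbb R^l$ with bounded imaginary part. By Lemma 2, its coefficient on a chamber can be read by restricting to a small ball of real parts about a generic point $s$ of that chamber. It is found by continuing the branch from $r$ to $s$ along $D_w$, and then scaling the imaginary parts to zero.

Consider a factor $x_a-x_{a'}$ or $x_a-z_p$, with its sign chosen so that it is negative at $r$. Whenever its real part vanishes on $D_w$, its imaginary part is negative. So its argument increases by $\pi$ if the order of the two points is reversed at $s$, and is unchanged otherwise. Thus $\operatorname{Im}\zeta$ increases by $\pi\deg\sigma$, where $\sigma$ is the bijection between the words of $r$ and $s$. The coefficient is therefore $q^{\deg\sigma}$. Summing over the $\Sigma$-orbit of $s$ and using Lemma 1(b) proves the first formula.

For $D'_w$ the same computation gives the sum over those $\sigma$ that preserve the order within each run. Every bijection is uniquely a permutation within the runs followed by such a $\sigma$, and the degrees add. A run of $r$ letters $i$ contributes the factor
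$$\sum_{g\in S_r}q_i^{-2\ell(g)}=q_i^{-r(r-1)/2}[r]_{q_i}!\,.\qquad∎$$

For nonempty $J\subset\{1,\dots,l\}$, put $\beta=\sum_{a\in J}\alpha(a)$. The sum of the exponents of those factors of $f$ that involve some $x_a$ with $a\in J$ is
$$d_J=(\beta,\mu)+\tfrac12(\beta,\beta)+(\rho,\beta).$$

**Lemma 4.** *We have $d_J>0$.*

*Proof.* Write $\beta=\sum s_i\nu_i\alpha_i$ with $0\le s_i\le1$. Then
$$(\beta,\beta)=\sum_is_i^2\nu_i(\alpha_i,\nu)-\tfrac12\sum_{i\ne j}(s_i-s_j)^2\nu_i\nu_j(\alpha_i,\alpha_j).$$
We have $(\alpha_i,\alpha_j)\le0$ for $i\neq j$, and $\nu=\lambda-\mu$ with $\lambda,\mu$ dominant. Hence
$$(\beta,\beta)\ge-\sum_i s_i^2\nu_i(\alpha_i,\mu)\ge-(\beta,\mu).$$
So $d_J\ge\frac12(\beta,\mu)+(\rho,\beta)>0$. ∎

**Lemma 5.** *Over $\mathbb K$, each $D_w$ is homologous to a compact cycle $u_w$, through a chain in $X$ whose support is closed in $\mathbb C^l/\Sigma$. Consequently $\{u_w,C\}=\{D_w,C\}$ for $C\in H_{\mathbb K}$.*

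*Proof.* Put $N=\mathbb C^l/\Sigma$, and let $j:X\to N$ and $j':N\to(\mathbb P^1)^l/\Sigma$ be the inclusions. By Poincaré duality, the map from $H^c$ to the homology of $X$ with supports closed in $N$ is
$$H^l_c(N,j_!L_{\mathbb K})\to H^l(N,j_!L_{\mathbb K}).$$
It is an isomorphism if the stalks of $Rj'_*j_!L_{\mathbb K}$ vanish outside $N$.

Take a point whose infinite coordinates are those indexed by $J$. It has a basis of neighbourhoods in which $|x_a|>R$ for $a\in J$ and the other coordinates lie in small discs. Simultaneous rotation of the $x_a$, $a\in J$, preserves these neighbourhoods and their intersections with $N$ and $X$. This flow lifts to $j_!L_{\mathbb K}$, and a full turn acts by the scalar $q^{\pm2d_J}$. By homotopy invariance, a full turn also acts as the identity on cohomology. Since $1-q^{2d_J}$ is a unit of $\mathbb K$ by Lemma 4, the cohomology vanishes.

For the last assertion, a subset of $X$ that is closed in $N$ meets every bounded closed subset of $X$ in a compact set. ∎

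**Proposition.** *The natural map $\iota:H^c\to H_{\mathbb K}$ has image $\operatorname{cyc}(S)$. If $\iota u=\operatorname{cyc}(\varphi)$, then*
$$\{u,\operatorname{cyc}(\varphi')\}=(\varphi,\varphi')\qquad(\varphi'\in S),\tag6$$
$$\varphi(m_w/[w]!)\in q^{\mathbb Z}\,\{D'_w,u\}.\tag7$$

*Proof.* By (5) and Lemma 5, the chamber coefficients are computed by pairing with compact cycles. Hence $H_{\mathbb K}\to H^{\rm lf}$ is injective.

Given $u\in H^c$, put $\varphi(m_w)=\{D_w,u\}$. If $\sum c_wm_w=0$, then $\sum c_wD_w=0$ in $H^{\rm lf}$ by Lemma 3. So $\varphi$ is a well-defined element of $M^*$. By (5) and (2), $\varphi\in S$ and $\iota u=\operatorname{cyc}(\varphi)$. Lemma 3 also gives (7).

Conversely, let $\varphi\in S$. Since the form on $M$ is perfect, $\varphi=(\sum c_wm_w,\ \cdot\ )$ for some $c_w\in\mathbb K$. By Lemma 3, $u=\sum c_wu_w$ equals $\operatorname{cyc}(\varphi)$ in $H^{\rm lf}$, and hence in $H_{\mathbb K}$. For this $u$, formula (5) gives
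$$\{u,\operatorname{cyc}(\varphi')\}=\sum c_w\varphi'(m_w)=(\varphi,\varphi').$$
Finally, $\operatorname{cyc}(\varphi')$ is itself represented by a compact cycle. So the left side of (6) depends only on $\iota u$, and (6) holds for every $u$. ∎

## 5. Thimbles and their intersections

**Lemma 6.** *There are a finite conjugation-invariant set $\Omega\subset\mathbb C^*$, containing the critical values of $f$, and a smooth conjugation-invariant vector field $\xi$ of type $(1,0)$ on $X\setminus f^{-1}\Omega$, with $\xi(\log f)=1$, such that:*

*(a) every compact piecewise smooth path $\zeta(s)$ avoiding $\widetilde\Omega$ lifts along $\zeta'(s)\xi$ from every initial point;*

*(b) along a leftward horizontal ray avoiding $\widetilde\Omega$, the lifts starting in a compact set stay in a bounded set that depends only on that compact set.*

*In particular, $f$ is a locally trivial fibration outside $\Omega$.*

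*Proof.* Choose a smooth projective compactification $\overline Y$ of $Y$ that dominates $\mathbb P^l$ and has simple normal crossing boundary. Let $Z$ be the zero set of $d\log f$, viewed as a section of the logarithmic cotangent bundle. At a point of $Z$, the residues along all boundary components through that point vanish. So $f$ is holomorphic and nonzero near $Z$. As $Z$ is a compact variety, $f(Z)$ is finite. Let $\Omega$ be the union of $f(Z)$ and its conjugate.

A partition of unity gives a smooth section $\xi_0$ of the logarithmic tangent bundle over $\overline Y\setminus Z$ with $\xi_0(\log f)=1$. If $Q\subset\mathbb C^*\setminus\Omega$ is compact, the closure of $f^{-1}Q$ in $\overline Y$ misses $Z$. So $\xi_0$ has the following property.

(∗) For each such $Q$, the derivatives along the field of $\log(1+|x|^2)$, and of the logarithm of each linear factor of $f$, are bounded on $f^{-1}Q$.

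We now modify $\xi_0$ near infinity. For large $\Gamma$ and nonempty $J$, let $U_J\subset Y$ be the open set where every $|x_a|$ with $a\in J$ exceeds $\Gamma$ times each of $1$, the $|z_p|$, and the $|x_{a'}|$ with $a'\notin J$. These sets cover $\{|x|\ge R\}$ for large $R$. On $U_J$, the field $\mathcal E_J=\sum_{a\in J}x_a\partial/\partial x_a$ satisfies
$$\mathcal E_J(\log f)=d_J+O(1/\Gamma).$$
By Lemma 4, the field $\xi_J=\mathcal E_J/\mathcal E_J(\log f)$ is defined on $U_J$, satisfies (∗) there, and has $\operatorname{Re}\xi_J(|x|^2)>0$.

Patch $\xi_0$ and the $\xi_J$ by a partition of unity, using only the $\xi_J$ where $|x|\ge R+1$. Then average over $\Sigma$ and conjugation. The resulting field $\xi$ satisfies (∗), so its trajectories cannot leave all compact subsets of $Y$ in finite time. This proves (a). Along $-\xi$, the norm $|x|$ decreases wherever $|x|\ge R+1$. This proves (b). ∎

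Call the thimbles of §2.3 *upper*. We also need *lower* thimbles, defined in the same way with $\omega-\mathrm i\delta$ and $\omega-2\mathrm i\delta$.

The map $(x,\zeta)\mapsto(\bar x,\bar\zeta)$, together with $q\mapsto q^{-1}$, defines an antilinear involution $C\mapsto\overline C$ of $H$. It fixes every chamber. It takes an upper thimble at $\omega$ to a lower thimble at $\bar\omega$.

Fix a vertical line $\operatorname{Re}\zeta=-R_0$ to the left of all the discs $B_\omega$, and put $X_-=\{|f|\le e^{-R_0}\}$.

**Lemma 7.** *We have $H_*(X_-;L_{\mathbb K})=0$. Let $T$ be an upper or lower thimble whose tail crosses the vertical line at $\zeta_1$, and let $T_0$ be $T$ truncated there. Then there is a compact cycle $u=T_0+P$ such that:*

*(a) $P$ is a finite chain over the segment $[\zeta_1,\zeta_1+2\pi\mathrm i]$, with coefficients in $\mathbb Z[[q^2]]$;*

*(b) $u-T$ bounds a locally finite chain on whose support $|x|$ and $|f|$ are bounded.*

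*Proof.* The fibre $F=\widetilde X(\zeta_1)$ is an algebraic variety, so $H_*(F;\varepsilon)$ is finitely generated. Let $h:F\to F$ be transport along the segment, followed by $\tau^{-1}$. Then $1-q^2h$ is invertible on $H_*(F;\varepsilon)\otimes\mathbb Z[[q^2]]$, with inverse $\sum_{k\ge0}q^{2k}h^k$. The space $X_-$ is homotopy equivalent to the mapping torus of $h$, so the Wang sequence gives the first assertion.

Let $y_1,\dots,y_m$ be cycles generating $H_{l-1}(F;\varepsilon)$. Let $P_j$ be the chain swept out by $y_j$ over the segment, so that $\partial P_j=(q^2h-1)y_j$. Choose $c_j\in\mathbb Z[[q^2]]$ with
$$(1-q^2h)\sum_j c_j[y_j]=[\partial T_0].$$
Then $\partial(T_0+\sum c_jP_j)=-\partial P_0$ for a finite chain $P_0$ in $F$ with coefficients in $\mathbb Z[[q^2]]$. Take $P=P_0+\sum c_jP_j$. This proves (a).

For (b), transport $P$ horizontally to $\operatorname{Re}\zeta=-\infty$. The chain swept out is locally finite because $f\to0$, and it is bounded by Lemma 6(b). Its boundary is $\pm(u-T)$. ∎

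The same construction on the far right replaces an opposite thimble by a compact cycle, changing it only where $|f|$ is large. So pairing with an opposite thimble is well defined on the classes of thimbles in $H$.

**Lemma 8.** *Every upper or lower thimble equals $\operatorname{cyc}(\varphi)$ for some $\varphi=\sum\varphi_bb$ with all $\varphi_b\in A$.*

*Proof.* By Lemma 7 and the Proposition, $T=\iota u=\operatorname{cyc}(\varphi)$ with $\varphi\in S$.

On a bounded part of $D'_w$, the only linear factors of $f$ that can approach zero are differences of two points in the same run. They have negative exponents $-2d_i$. So the part of $D'_w$ where $|x|$ and $|f|$ are at most a given constant is compact. By Lemma 7(b),
$$\{D'_w,u\}=\{D'_w,T\}.$$
The right side pairs two $A$-cycles with compact intersection, so it lies in $A$. By (7) and Lemma 1(a), $\varphi(M_A)\subset A$. Each $\varphi_b$ is the value of $\varphi$ on a basis vector of $M_A$. ∎

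The next lemma is the key estimate.

**Lemma 9.** *Let $T=\operatorname{cyc}(\varphi)$ and $T'=\operatorname{cyc}(\varphi')$ be unnormalized upper or lower thimbles at $\omega$ and $\omega'$. Put $\theta=\operatorname{Im}\omega$ and $\theta'=\operatorname{Im}\omega'$.*

*(a) We have $(\varphi,\varphi')\in\mathbb Z((q^2))$ and $\operatorname{ord}(\varphi,\varphi')\ge(\theta+\theta')/\pi$.*

*(b) Suppose both thimbles are upper, with heads $\gamma,\gamma'$, and $\theta+\theta'=2\pi k$. Then the coefficient of $q^{2k}$ in $(\varphi,\varphi')$ is $\langle\gamma,\gamma'\rangle$ if $e^{\omega'}=\overline{e^\omega}$, and is zero otherwise.*

*Proof.* By (6), $(\varphi,\varphi')=\{u,T'\}$, with $u$ as in Lemma 7. Replace $q^2$ by $\tau$ in $u$. This gives an integral locally finite $\varepsilon$-cycle $\widehat T$ in $\widetilde X$. It lies properly over the union of $B_\omega$, the tail as far as $\zeta_1$, and the **upward** vertical ray from $\zeta_1$.

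Let $T'_k$ be the image of $T'$ under $(x,\zeta)\mapsto(\bar x,\bar\zeta+2\pi\mathrm ik)$. By the definition of the pairing,
$$\{u,T'\}=\sum_{k\in\mathbb Z}(\widehat T\cdot T'_k)\,q^{2k}.$$
The cycle $\widehat T$ lies over $\operatorname{Im}\zeta\ge\theta-2\delta$. The cycle $T'_k$ lies over $|\operatorname{Im}\zeta-(2\pi k-\theta')|\le2\delta$. So they can meet only if $2\pi k-\theta'\ge\theta-4\delta$. Both $\theta$ and $2\pi k-\theta'$ are imaginary parts of points of $\widetilde\Omega$. The choice of $\delta$ therefore forces $2\pi k\ge\theta+\theta'$. This proves (a).

In case (b), the discs carrying the heads of $\widehat T$ and $T'_k$ are centred on the same horizontal line. Outside its head, $\widehat T$ runs above all discs on that line. Outside its head, $T'_k$ runs below them. So only the heads contribute. They lie over disjoint discs unless $e^{\omega'}=\overline{e^\omega}$, and in that case their intersection number is $\langle\gamma,\gamma'\rangle$. ∎

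## 6. Proofs of the theorems

### Proof of Theorem 1

**Step 1: the coefficients are integers.** Write $T_\omega(\gamma)=\sum\varphi_b\operatorname{cyc}(b)$ with $\varphi_b\in A$, by Lemma 8. Put $\theta=\operatorname{Im}\omega$. Lemma 9(a) with $T'=T$, together with (4), gives
$$\operatorname{ord}\varphi_b\ge\theta/\pi\qquad\text{for all }b .$$

By (A1), each $b(v_\Delta)$ is invariant under $q\mapsto q^{-1}$. So $\operatorname{cyc}(b)$ is fixed by the involution of $H$. Hence the lower thimble $\overline{T_\omega(\gamma)}$ at $\bar\omega$ has coefficients $\varphi_b(q^{-1})$. The same estimate applied to it gives
$$\operatorname{ord}\varphi_b(q^{-1})\ge-\theta/\pi .$$

Thus the only exponent that can occur in the Laurent polynomial $\varphi_b$ is $\theta/\pi$. If $t=e^\omega$ is not real, then $\theta/\pi\notin\mathbb Z$ and the thimble is zero. This proves part 1. If $t$ is real, we obtain
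$$T(\gamma)=\operatorname{cyc}(\mathbf n(\gamma))\qquad\text{with }\mathbf n(\gamma)\in\mathbb Z\mathcal B .$$

**Step 2: orthogonality.** Give $\mathbb Z\mathcal B$ the dot product for which $\mathcal B$ is orthonormal. Let $\gamma\in\Lambda_t$ and $\gamma'\in\Lambda_{t'}$ with $t,t'$ real. By (3), $\mathbf n(\gamma)\cdot\mathbf n(\gamma')$ is the coefficient of $q^{(\theta+\theta')/\pi}$ in the pairing of the unnormalized thimbles. If this exponent is odd, then $t\neq t'$ and the coefficient is zero by Lemma 9(a). If it is even, Lemma 9(b) applies. Therefore
$$\mathbf n(\gamma)\cdot\mathbf n(\gamma')=\begin{cases}\langle\gamma,\gamma'\rangle,&t=t',\\0,&t\ne t'.\end{cases}\tag8$$

**Step 3: the thimbles span.** In $\mathbb C^*$, take the union of the punctured disc $0<|t|\le e^{-R_0}$, the discs $\exp B_\omega$, and the images of the truncated tails. Make the tails disjoint by a small homotopy: among discs on one horizontal line, give a slightly greater height to tails that start further right.

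The space $\mathbb C^*$ deformation retracts onto this union. The retraction lifts to $X$, because $f$ is a fibration outside $\Omega$. Excision and the flatness of $\mathbb K$ over $\mathbb Z$ give
$$H_l(X,X_-;L_{\mathbb K})\cong\bigoplus_{t\in\Omega}\Lambda_t\otimes\mathbb K ,$$
where a vanishing class corresponds to its truncated thimble.

By Lemma 7, $H^c$ maps isomorphically onto this group, so $H^c$ is spanned by the compact cycles $u$ of upper thimbles. By the Proposition and Step 1, the vectors $\mathbf n(\gamma)$ span $\mathbb K\mathcal B$ over $\mathbb K$. Write $b\in\mathcal B$ as $\sum_j c_j(q)\,\mathbf n(\gamma_j)$ and take constant terms. This shows that the $\mathbf n(\gamma)$ span $\mathbb Z\mathcal B$ over $\mathbb Z$.

Together with (8), this gives an orthogonal decomposition
$$\mathbb Z\mathcal B=\bigoplus_{t\in\Omega\cap\mathbb R}\mathbf n(\Lambda_t).$$
In an orthogonal sum of positive definite integral lattices, a vector of norm $1$ lies in a single summand. So each $\mathbf n(\Lambda_t)$ is spanned by a subset of $\mathcal B$, and these subsets partition $\mathcal B$. By (8), $\mathbf n$ induces an isometry from $\Lambda_t/\mathrm{rad}$ onto $\mathbf n(\Lambda_t)$. This proves parts 2 and 3.

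**Step 4: opposite thimbles.** Use the notation of the proof of Lemma 9, with $T'$ upper. The cycle $T^\vee_\omega(\gamma)$ lies over the strip $|\operatorname{Im}\zeta-\theta|\le2\delta$. So it can meet $T'_k$ only when $2\pi k=\theta+\theta'$. As in Lemma 9(b), only the heads then contribute. For real $t,t'$, comparison with (8) gives
$$\{T^\vee(\gamma),T(\gamma')\}=\mathbf n(\gamma)\cdot\mathbf n(\gamma').$$
This proves part 4.

**Step 5: critical points.** Let $c,c'$ be nondegenerate critical points with $f(c')=\overline{f(c)}$. The disc $\gamma_c$ lies over $[\omega,\omega+\mathrm i\delta]$, and its only point over $\omega$ is $c$. The conjugate of $\gamma_{c'}$ lies over $[\omega-\mathrm i\delta,\omega]$, and its only point over $\omega$ is $\overline{c'}$.

The two discs are therefore disjoint unless $c'=\bar c$. In that case they meet only at $c$. In Morse coordinates $\zeta-\omega=\sum y_a^2$ they are locally $e^{\pi\mathrm i/4}\mathbb R^l$ and $e^{-\pi\mathrm i/4}\mathbb R^l$, which are transverse. Thus
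$$\langle\gamma_c,\gamma_{c'}\rangle=\begin{cases}\pm1,&c'=\bar c,\\0,&c'\ne\bar c.\end{cases}\tag9$$

Lemma 9(b) with $c'=\bar c$ shows that the thimble of $c$ is nonzero. By part 1, $f(c)$ is real. By (8),
$$\langle\gamma_c,\gamma_c\rangle=\mathbf n(\gamma_c)\cdot\mathbf n(\gamma_c)>0 .$$
Now (9) forces $c=\bar c$ and $\mathbf n(\gamma_c)\cdot\mathbf n(\gamma_c)=1$. So $\mathbf n(\gamma_c)\in\pm\mathcal B$. By (8) and (9), distinct critical points give orthogonal vectors. This proves part 5, and the Corollary follows by counting. ∎

### Proof of Theorem 2

Put $V'=V_{\lambda_0}\otimes V$. In depths at most $\nu$, the module $V_{\lambda_0}$ agrees with the Verma module. By the triangularity used in Lemma 1(a), the tensor product of this Verma module with $V$ is a free $U^-$-module on $\eta_0\otimes V$. Hence
$$V'[\lambda_0+\mu]=\big(\eta_0\otimes V[\mu]\big)\ \oplus\ \Big(\sum_iF_iV'\Big)[\lambda_0+\mu].$$

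By (A1), the first summand is spanned by the canonical vectors $\eta_0\otimes y$, with $y$ canonical in $V[\mu]$. By (A2) and a dimension count, the second summand is spanned by all the other canonical vectors of this weight. So $b'\mapsto b'(\eta_0\otimes\cdot)$ is a bijection from the set $\mathcal B$ for $V'$ onto the dual canonical basis of $V[\mu]$.

Every bounded chamber has a word of the form $z_0w$, and $v_{z_0w}=\eta_0\otimes v_w$. Thus $\operatorname{cyc}(b')$ is the cycle displayed in Theorem 2, and Theorem 1(3) completes the proof. ∎
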